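\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\avg}[1]{\langle #1\rangle_Q}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\dist}{dist}

\title{Uniform Decoupling for Convex Curves without $\epsilon$-loss}
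\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove $\ell^2L^p$ decoupling for every convex curve in the plane, split into $N$ arcs of arbitrary lengths, with a constant that depends only on $p$ when $2\le p<6$. For $p>6$ we obtain the optimal constant $C_pN^{1/2-3/p}$, and for $p=6$ the constant $C\log N$. The main step is a weak-type $L^6$ estimate with no loss. It also gives the sharp bound $CN^3\log N$ for the three-fold additive energy of any $N$ points in convex position.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $\gamma:[0,1]\to\R$ be continuous and convex, with graph $\Gamma$. Given $R>0$ and an interval $J\subseteq[0,1]$, put
$$\mathcal N_{R^{-1}}(\Gamma,J):=\{\xi\in\R^2:\xi_1\in J,\ |\xi_2-\gamma(\xi_1)|\le R^{-1}\},\qquad \widehat{f_J}(\xi):=\chi_J(\xi_1)\widehat f(\xi).$$
If $\J$ is a partition of $[0,1]$ into intervals, we write $\Dec_p(\Gamma,R,\J)$ for the least $D$ such that
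\begin{equation}\label{eq:dec}
\|f\|_{L^p(\R^2)}\le D\Big(\sum_{J\in\J}\|f_J\|_{L^p(\R^2)}^2\Big)^{1/2}
\end{equation}
whenever $f$ is a Schwartz function with Fourier support in $\mathcal N_{R^{-1}}(\Gamma,[0,1])$.

For the parabola and intervals of length $R^{-1/2}$, Bourgain and Demeter \cite{BD} proved $\Dec_6\lesssim_\epsilon R^\epsilon$. Guth, Maldague and Wang \cite{GMW} lowered this to a power of $\log R$ by a high/low argument. Roy \cite{Roy} carried their argument over to convex curves with no regularity, under the normalisation
\begin{equation}\label{eq:norm}
0\le\gamma_R'(0)\le\gamma_L'(1)\le1 .
\end{equation}
Following Seeger and Ziesler \cite{SZ}, a \emph{cap} is the set of points of $\Gamma$ at distance less than $R^{-1}$ from a supporting line, and $N(\Gamma,R^{-1})$ is the least number of caps that cover $\Gamma$. Roy calls a cover $\J$ of $[0,1]$ by intervals an \emph{ideal partition} if
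\begin{enumerate}[label=(J\arabic*)]
\item $(b-a)(\gamma_L'(b)-\gamma_R'(a))\le2R^{-1}$ for every $[a,b]\in\J$;
\item $\#\J\lesssim_\epsilon R^\epsilon N(\Gamma,R^{-1})$;
\item $|J|\ge R^{-1}$ for every $J\in\J$.
\end{enumerate}

\begin{ltheorem}[{\cite[Theorem 1.5]{Roy}}]\label{thm:roy}
Assume \eqref{eq:norm}. Given $\epsilon>0$ and $R\ge1$, some ideal partition $\J$, which depends on $\epsilon$, satisfies $\Dec_6(\Gamma,R,\J)\le C_\epsilon R^\epsilon$. The constant $C_\epsilon$ does not depend on $\Gamma$.
\end{ltheorem}

There have since been advances in two directions. The first replaces $R$ by the number of pieces. Cushman, Demeter and Wu \cite{CDW1} showed that any $N$ points on a strictly convex curve have three-fold additive energy $O_\epsilon(N^{3+\epsilon})$. They then proved the following, and remarked that it has a version for strictly convex curves.

\begin{ltheorem}[\cite{CDW2}]\label{thm:cdw}
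Let $\Gamma$ be the parabola and let $\J$ be any partition into $N$ intervals, the shortest of which has length $\ell$. If $R^{-1}=A\ell^2$, then $\Dec_6(\Gamma,R,\J)\le C_{A,\epsilon}N^\epsilon$.
\end{ltheorem}

The second direction removes the loss. Deng, Fan, Guo, Guo and Luo \cite{DFGGL} proved a lossless weak-type $L^6$ estimate for exponential sums over the integer parabola. Independently, Li and Yung \cite{LY} proved the $L^6$ bound with loss $(\log N)^{1/6}$ for rational points on the parabola and the circle. Both proofs are $p$-adic. Over the reals, Du obtained the following by pruning wave packets.

\begin{ltheorem}[\cite{Du}]\label{thm:du}
For the parabola and intervals of length $R^{-1/2}$, we have $\Dec_p\lesssim_p1$ when $2\le p<6$, and $\Dec_6\lesssim\log R$.
\end{ltheorem}

\subsection{Main result}
We prove bounds with the generality of Theorems \ref{thm:roy} and \ref{thm:cdw} and the strength of Theorem \ref{thm:du}.

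\begin{definition}[Depth]
For $J=[a,b]$, let $\ell_J$ be the affine function that agrees with $\gamma$ at $a$ and $b$. The \emph{depth} of $J$ is $\dep(J):=\max_J(\ell_J-\gamma)$.
\end{definition}

For $N\ge1$, set
$$D_p(N):=\begin{cases}1,&2\le p<6,\\ \log(2N),&p=6,\\ N^{1/2-3/p},&6<p<\infty.\end{cases}$$

\begin{theorem}\label{thm:main}
Let $\gamma$ be any continuous convex function on $[0,1]$, and let $A\ge1$, $R>0$ and $2\le p<\infty$. Let $\J$ be a partition of $[0,1]$ into $N$ intervals such that $\dep(J)\ge(AR)^{-1}$ for every $J\in\J$, except possibly the first and the last. Then
$$\Dec_p(\Gamma,R,\J)\le C_{p,A}\,D_p(N),$$
where $C_{p,A}$ depends only on $p$ and $A$.
\end{theorem}

The hypothesis prevents us from cutting a piece that is flat at scale $R^{-1}$ into many parts. On the parabola $\dep(J)=|J|^2/4$, so Theorem \ref{thm:main} contains Theorem \ref{thm:du}, and it replaces $N^\epsilon$ by $\log(2N)$ in Theorem \ref{thm:cdw}. In the setting of Theorem \ref{thm:roy} it gives the following.

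\begin{corollary}\label{cor:ideal}
Assume \eqref{eq:norm} and let $R\ge1$. There is an ideal partition $\J$, depending only on $\Gamma$ and $R$, such that $\#\J\lesssim N(\Gamma,R^{-1})\log(2R)$ and
$$\Dec_p(\Gamma,R,\J)\lesssim_p D_p\big(\min\{N(\Gamma,R^{-1}),R^{1/2}\}\big)\qquad\text{for all } 2\le p<\infty .$$
In particular $\Dec_6\lesssim\log(2R)$, and $\Dec_p\lesssim_p1$ for $p<6$, uniformly in $\Gamma$.
\end{corollary}

These results rest on an endpoint estimate in which neither a curve nor a scale appears.

\begin{definition}[Convex chains]
Non-empty compact sets $\theta_1,\dots,\theta_N\subset\R^2$ form a \emph{convex chain} if the following hold for all $\xi\in\theta_i$, $\eta\in\theta_j$ and $\zeta\in\theta_k$:
\begin{enumerate}[label=(C\arabic*)]
\item if $i<j$, then $\xi_1<\eta_1$;
\item if $i<j<k$, then $\eta$ lies strictly below the segment joining $\xi$ to $\zeta$.
\end{enumerate}
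\end{definition}

\begin{theorem}\label{thm:weak}
Let $\theta_1,\dots,\theta_N$ be a convex chain, and let $f_j\in L^2(\R^2)$ have Fourier support in $\theta_j$. Put
$$F:=\sum_jf_j,\qquad\beta:=\sum_j\|f_j\|_\infty^2,\qquad M:=\sum_j\|f_j\|_2^2 .$$
Then, with an absolute constant $C$,
\begin{equation}\label{eq:weak}
\alpha^6\,|\{|F|>\alpha\}|\le C\beta^2M\qquad\text{for all }\alpha>0 .
\end{equation}
\end{theorem}

For the canonical boxes of the parabola, \eqref{eq:weak} is the main step of \cite{Du}. Since $|F|^2\le N\beta$ and $\|F\|_2^2=M$, integrating \eqref{eq:weak} over $\beta^{1/2}\le\alpha\le(N\beta)^{1/2}$ gives
\begin{equation}\label{eq:strong}
\|F\|_p^p\lesssim_p B_p(N)^p\,\beta^{p/2-1}M,\qquad B_p(N):=\begin{cases}D_p(N),&p\ne6,\\(\log 2N)^{1/6},&p=6,\end{cases}
\end{equation}
for $2\le p<\infty$. The case $p=6$ is the form of the key inequality in \cite{Roy}, with $\log(2N)$ in place of a power of $R$.

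We say that a finite set $\Lambda\subset\R^2$ is \emph{in convex position} if each of its points is a vertex of its convex hull. For a trigonometric polynomial $P$, let $\|P\|_{\mathbb B^p}^p:=\lim_{L\to\infty}(2L)^{-2}\int_{[-L,L]^2}|P|^p$.

\begin{corollary}\label{cor:sums}
Let $\Lambda$ be a set of $N$ points in convex position, and let $2\le p<\infty$. For all coefficients $a_\xi\in\mathbb C$,
$$\Big\|\sum_{\xi\in\Lambda}a_\xi e^{2\pi i\xi\cdot x}\Big\|_{\mathbb B^p}\lesssim_pB_p(N)\Big(\sum_{\xi\in\Lambda}|a_\xi|^2\Big)^{1/2}.$$
In particular, $\xi^1+\xi^2+\xi^3=\xi^4+\xi^5+\xi^6$ has $O(N^3\log(2N))$ solutions in $\Lambda$.
\end{corollary}

This replaces the factor $N^\epsilon$ in \cite{CDW1} by the sharp one. It also removes the arithmetic hypotheses from the corresponding bounds in \cite{DFGGL,LY}.

\begin{remark}\label{rem:gap}
The dependence on $N$ is optimal in \eqref{eq:strong} and Corollary \ref{cor:sums} for every $p$, and in Theorem \ref{thm:main} for every $p\neq6$ (see \S\ref{sec:examples}). At $p=6$, Theorem \ref{thm:main} leaves a gap: the worst decoupling constant lies between $c(\log N)^{1/6}$ and $C\log N$. We expect the lower bound to be the truth, but we have not proved this. To our knowledge the same gap remains for the parabola.
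\end{remark}

\subsection{Features of the argument}
The proof of Theorem \ref{thm:weak} is a high/low argument in the sense of \cite{GMW}, combined with the broad/narrow method of \cite{BG}. The arguments in \cite{GMW,Roy,DFGGL,LY} pass through a sequence of scales and prune at each one. Ours uses a single square function for each level $\alpha$, and it does not prune.

\subsubsection*{Blocks of equal mass}
We group consecutive $f_j$ into $K\approx\alpha^2/\beta$ blocks, each carrying at most a $1/K$ share of $\beta$. The off-diagonal part $H$ of the resulting square function satisfies $\|H\|_2^2\lesssim\beta M/K$. This uses only the absence of parallelograms in a convex chain, as in the argument of C\'ordoba and Fefferman (see \cite{Fef}) and the type IV superorthogonality of \cite{GPRY}. The idea of working with the order of the frequencies, rather than their distances, comes from \cite{CDW1,CDW2}.

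\subsubsection*{Scales chosen by the level set}
The blocks may have unrelated lengths, so they single out no spatial scale. We take instead the maximal dyadic squares in which the broad part of the level set has density greater than $K^{-2}$. A local $L^4$ estimate forces $H$ to be large on average near each of them. The level set therefore has measure at most about $K^{-2}\beta^{-2}\|H\|_2^2\lesssim K^{-3}M/\beta$, which is \eqref{eq:weak}.

\subsubsection*{Truncation}
To reach \eqref{eq:dec} we split each $f_J$ according to amplitude, as in \cite[\S5]{GMW}. A box on a general convex curve cannot be dilated, because its neighbours may be much smaller. We use a theorem of Kislyakov and Xu \cite{KX} to truncate without enlarging the Fourier support. Apart from standard Calder\'on--Zygmund and Littlewood--Paley theory, this is the only result that the upper bounds quote.

\subsection{Notation}
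Logarithms have base $2$. We write $X\lesssim Y$ if $X\le CY$ with $C$ absolute, and subscripts record any parameters on which $C$ may depend. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Norms $\|\cdot\|_p$ are taken on $\R^2$, and $\mathcal M$ is the Hardy--Littlewood maximal operator. The intervals of a partition are closed and may share endpoints.

\section{Preliminaries}
\subsection{The geometry of convex chains}
Fix a convex chain $\theta_1,\dots,\theta_N$. Any subfamily is again a convex chain, and so is any family of non-empty compact subsets $\theta_j'\subseteq\theta_j$.

\begin{lemma}\label{lem:chain}
Let $\xi^1,\dots,\xi^4$ belong to four different sets of the chain, listed from left to right.
\begin{enumerate}[label=(\roman*)]
\item The slope of $\xi^2-\xi^1$ is strictly less than that of $\xi^4-\xi^3$.
\item The sum of two of the points is never equal to the sum of the other two.
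\end{enumerate}
\end{lemma}
\begin{proof}
By (C2), the slopes of $\xi^2-\xi^1$, $\xi^3-\xi^2$ and $\xi^4-\xi^3$ are strictly increasing. This gives (i). In (ii), comparing first coordinates rules out every pairing except $\xi^1+\xi^4=\xi^2+\xi^3$, and that one contradicts (i).
\end{proof}

\begin{definition}[Transverse families]
Two disjoint sets of indices $\A$ and $\B$ are \emph{transverse} if, after an invertible linear change of the frequency variable,
\begin{equation}\label{eq:trans}
\begin{aligned}
\theta_j-\theta_i&\subset\{\eta:\eta_1>0,\ |\eta_2|\le\tfrac34\eta_1\}&&\text{for all } i<j\text{ in }\A,\\
\theta_j-\theta_i&\subset\{\eta:\eta_2>0,\ |\eta_1|\le\tfrac34\eta_2\}&&\text{for all } i<j\text{ in }\B.
\end{aligned}
\end{equation}
\end{definition}

\begin{lemma}\label{lem:four}
Let $I_1,\dots,I_4$ be sets of at least two indices each, with $\max I_\nu<\min I_{\nu+1}$. Then two of them are transverse.
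\end{lemma}
\begin{proof}
Let $S_\nu$ be the smallest compact interval containing the slopes of all vectors in $\theta_j-\theta_i$, for $i<j$ in $I_\nu$. By Lemma \ref{lem:chain}(i), these intervals are disjoint and ordered from left to right. If $|S_2|\le|S_3|$, then $\dist(S_2,S_4)>|S_2|$. Otherwise $\dist(S_3,S_1)>|S_3|$. In both cases we have found two of the intervals, $S$ and $S'$, with $2d:=\dist(S,S')>|S|$.

Let $c$ be the centre of $S$. Then $|s-c|\le d$ on $S$. On $S'$ we have $|s-c|\ge2d$, and $s-c$ has constant sign there. With that sign, the map
$$\eta\mapsto\Big(\eta_1,\ \pm\frac{\eta_2-c\eta_1}{\sqrt2\,d}\Big)$$
gives \eqref{eq:trans}, because $1/\sqrt2<3/4$.
\end{proof}

\subsection{A reduction of the original problem}
We shall prove the following in \S\ref{sec:triangles}.

\begin{prop}\label{prop:tri}
Let $\theta_1,\dots,\theta_N$ be a convex chain of non-degenerate closed triangles, and let $f_j\in L^2(\R^2)$ have Fourier support in $\theta_j$. For $2\le p<\infty$,
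$$\Big\|\sum_jf_j\Big\|_p\lesssim_pD_p(N)\Big(\sum_j\|f_j\|_p^2\Big)^{1/2}.$$
\end{prop}

Subtracting an affine function $\ell$ from $\gamma$ does not change depths. Hence
\begin{equation}\label{eq:incr}
|(\gamma-\ell)(b)-(\gamma-\ell)(a)|\ge\dep([a,b])\qquad\text{if $\gamma-\ell$ is monotone on $[a,b]$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:tri}]
Write $\delta:=R^{-1}$, and list the intervals as $J_1,\dots,J_N$ from left to right. The triangle inequality disposes of $J_1$ and $J_N$. For $1<j<N$ and $J_j=[a,b]$, let $T_j$ be the triangle bounded by the chord over $J_j$ and the tangent lines at its ends, with slopes $\gamma_R'(a)$ and $\gamma_L'(b)$. It is non-degenerate because $\dep(J_j)>0$. Put
$$\theta_j:=T_j+\big(\{0\}\times[-\delta,\delta]\big)\supseteq\mathcal N_\delta(\Gamma,J_j).$$

Let $m:=\lfloor2A\rfloor+2$. We claim that the $\theta_j$ with $j$ in a fixed residue class modulo $m$ form a convex chain. Condition (C1) is clear. For (C2), take $i<j<k$ in the class, and set $h(\xi):=\xi_2-\ell_{J_j}(\xi_1)$. Then $h\le0$ on $T_j$, so $h\le\delta$ on $\theta_j$.

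The function $\gamma-\ell_{J_j}$ vanishes at the right endpoint of $J_j$ and is non-decreasing from there on. At least $m-1$ intervals lie between $J_j$ and $J_k$. By \eqref{eq:incr}, the value of $h$ at the left vertex of $T_k$ is at least $(m-1)\delta/A>2\delta$. The two sides of $T_k$ that leave this vertex have slope at least that of $\ell_{J_j}$. Hence $h>2\delta$ on $T_k$, and $h>\delta$ on $\theta_k$. By symmetry $h>\delta$ on $\theta_i$. This proves (C2).

Each $\theta_j$ is a convex polygon with at most five sides, so it splits into at most three triangles. The Fourier projection onto a triangle is a product of three half-plane projections, and so has norm $O_p(1)$ on $L^p$. The functions $f_{J_j}$ thus split into at most $3m$ families, and we apply Proposition \ref{prop:tri} to each.
\end{proof}

\subsection{Obtaining the ideal partition}
\begin{proof}[Proof of Corollary \ref{cor:ideal}]
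Let $\delta:=R^{-1}$. By \eqref{eq:norm}, every interval satisfies
\begin{equation}\label{eq:deplen}
\dep([a,b])\le(b-a)(\gamma_L'(b)-\gamma_R'(a))\le b-a .
\end{equation}

\medskip\noindent\underline{Step 1: a coarse partition.}
Starting from $0$, choose consecutive intervals, each as long as possible subject to having depth at most $\delta$. All but the last have depth exactly $\delta$, and hence length at least $\delta$. If the last one is shorter than $\delta$, merge it with its predecessor. Since $\gamma$ increases by less than $\delta$ on the short interval, the merged interval has depth at most $2\delta$.

Call the resulting partition $\J_0$, and let $N_0:=\#\J_0$. Its members have length at least $\delta$ and depth at most $2\delta$, and all but the last have depth $\delta$. Theorem \ref{thm:main} gives $\Dec_p(\Gamma,R,\J_0)\lesssim_pD_p(N_0)$.

\medskip\noindent\underline{Step 2: counting.}
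By \eqref{eq:deplen} and Cauchy--Schwarz, $(N_0-1)\delta^{1/2}\le1$. Hence $N_0\le2R^{1/2}$.

Next we show that $N_0\lesssim N(\Gamma,\delta)$. The distance from $(t,\gamma(t))$ to a supporting line is convex or concave in $t$. So a cap consists of at most two arcs, each lying in a strip of width $\delta$. Let such an arc lie over the interval $I$, and let its depth be attained at $t_0$. The triangle spanned by the ends of the arc and $(t_0,\gamma(t_0))$ has area $|I|\dep(I)/2$ and diameter at most $\sqrt2|I|$. As it lies in the strip, $\dep(I)\le\sqrt2\,\delta$. Applying \eqref{eq:incr} with $\ell=\ell_I$ on each side of $t_0$, we see that $I$ meets $O(1)$ members of $\J_0$. The bound on $N_0$ follows.

\medskip\noindent\underline{Step 3: a lacunary refinement.}
Let $J=[a,b]\in\J_0$. Write $|J|=n\lambda$ with $n\in\mathbb N$ and $\delta\le\lambda<2\delta$. Cut $J$ at the points $a+k\lambda$ and $b-k\lambda$, where $k\le n/2$ is of the form $2^s$ or $3\cdot2^s$ with $s\ge0$, or $k=\lfloor n/2\rfloor$. Let $\J$ consist of all the resulting pieces, as $J$ varies. Each $J$ yields $O(\log 2R)$ pieces, of length at least $\delta$. This gives (J2), (J3) and the stated bound on $\#\J$.

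A piece of length $\lambda$ satisfies (J1) by \eqref{eq:norm}. Any other piece $[u,v]$ has $v-u\le d/2$, where $d$ is its distance from $\{a,b\}$. The function $\ell_J-\gamma$ is concave on $J$, with values in $[0,2\delta]$. Hence $\gamma_L'(v)-\gamma_R'(u)\le4\delta/d$, and (J1) holds again.

On either half of $J$, each dyadic interval measured from the nearer endpoint in units of $\lambda$ contains $O(1)$ pieces. The Littlewood--Paley inequality in the first variable and Minkowski's inequality therefore give
$$\|f_J\|_p^2\lesssim_p\sum_{J'\in\J,\ J'\subseteq J}\|f_{J'}\|_p^2\qquad(2\le p<\infty).$$
Together with Steps 1 and 2, this proves the corollary.
\end{proof}

\section{Blocks, high/low decomposition, and dense squares}
Throughout this section, $\theta_j$, $f_j$, $\beta$ and $M$ are as in Theorem \ref{thm:weak}. We discard any $f_j$ that vanish identically. For a set of indices $I$, write
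$$F_I:=\sum_{j\in I}f_j,\qquad g_I:=\sum_{j\in I}|f_j|^2,\qquad\beta(I):=\sum_{j\in I}\|f_j\|_\infty^2,\qquad M(I):=\sum_{j\in I}\|f_j\|_2^2 .$$
Then $g_I\le\beta(I)$ pointwise. The sets $\theta_j$ are disjoint, so $\|F_I\|_2^2=M(I)$.

\subsection{Blocks of equal mass}
A \emph{block} of an index set $\A$ is a set of at least two consecutive elements of $\A$.

\begin{lemma}\label{lem:blocks}
Let $\A$ be a set of indices and let $K\ge1$ be an integer. Then $\A$ can be partitioned into a set $E$ with $\#E\le2K$ and at most $K$ blocks $I$, each with $\beta(I)\le\beta/K$. Moreover, $|F_E|\le(2K\beta)^{1/2}$.
\end{lemma}
\begin{proof}
Starting from $0$, lay down consecutive half-open intervals of lengths $\|f_j\|_\infty^2$, $j\in\A$. They all lie in $[0,\beta)$. Put $j$ into $E$ if its interval contains one of the points $\nu\beta/K$, $0\le\nu<K$. Group the other indices according to the interval $(\nu\beta/K,(\nu+1)\beta/K)$ that contains theirs. Finally, move every group with a single element into $E$. The last assertion follows from Cauchy--Schwarz.
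\end{proof}

\subsection{High/low decomposition}
Given a family $\I$ of disjoint sets of indices, we split its square function as
\begin{equation}\label{eq:highlow}
G:=\sum_{I\in\I}|F_I|^2=\sum_{I\in\I}g_I+H .
\end{equation}
The first term on the right is the low part, and it is at most $\beta$ everywhere. The high part $H$ collects the products $f_i\overline{f_j}$ with $i\ne j$ in a common set $I$. The computation below is similar to one in \cite[\S2]{CDW2}.

\begin{lemma}[High Lemma]\label{lem:high}
We have $\|H\|_2^2\le8M\max_{I\in\I}\beta(I)$.
\end{lemma}
\begin{proof}
Write $H=2\operatorname{Re}H'$, where $H':=\sum_{I\in\I}\sum_{i<j\text{ in }I}\overline{f_i}f_j$. Then $\|H'\|_2^2$ is a sum of integrals
$$\int\overline{f_i}\,f_j\,f_k\,\overline{f_l},\qquad i<j,\quad k<l .$$
If the four indices are distinct, the integral vanishes, because $\theta_j-\theta_i$ and $\theta_l-\theta_k$ are disjoint by Lemma \ref{lem:chain}(ii). In the remaining terms all four indices lie in one set $I$, and $i=k$, $j=l$, $j=k$ or $i=l$. Only the first two of these cases can occur together.

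For $j\in I$, let $F_j^-$ and $F_j^+$ be the sums of $f_i$ over $i\in I$ with $i<j$ and with $i>j$, respectively. The total contribution of $I$ is
$$\sum_{j\in I}\int\Big(|f_j|^2|F_j^+|^2+|f_j|^2|F_j^-|^2+2\operatorname{Re}\big(f_j^2\,\overline{F_j^-F_j^+}\big)\Big)-\sum_{i<j\text{ in }I}\int|f_if_j|^2 .$$
This is at most
$$2\sum_{j\in I}\|f_j\|_\infty^2\big(\|F_j^-\|_2^2+\|F_j^+\|_2^2\big)\le2\beta(I)M(I).$$
Summing over $I$ completes the proof.
\end{proof}

\subsection{Auxiliary functions}
Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-\frac12,\frac12]^2$ and with $\widehat\phi$ supported in $[-1,1]^2$. Let $w:=\phi*(1+|\cdot|)^{-3}$. Then $w\approx(1+|\cdot|)^{-3}$, and $\widehat w$ is supported in $[-1,1]^2$. Fix also a Schwartz function $\psi$ with $\widehat\psi=1$ on $[-4,4]^2$.

For an axis-parallel square $Q$ with centre $x_Q$ and side $r^{-1}$, put
$$\phi_Q(x):=\phi(r(x-x_Q)),\quad w_Q(x):=w(r(x-x_Q)),\quad\psi_r(x):=r^2\psi(rx),\quad\avg{u}:=\frac1{|Q|}\int u\,w_Q .$$
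For $u\ge0$ we have
\begin{equation}\label{eq:weights}
u*|\psi_r|(x)\lesssim\frac{\avg u}{w_Q(x)}\quad(x\in\R^2),\qquad\qquad\avg u\lesssim\inf_{Q}\mathcal Mu .
\end{equation}
The first bound follows from $1+|y|\le(1+|x|)(1+|x-y|)$. The second follows by summing over dyadic annuli.

\subsection{High-domination on dense squares}
Let $\A$ and $\B$ be transverse. We work in coordinates in which \eqref{eq:trans} holds. The change of variables leaves $\beta$ unchanged, and it multiplies Lebesgue measure and all squared $L^2$ norms by the same factor. In particular, Lemma \ref{lem:high} remains valid.

\begin{lemma}[Local bilinear estimate]\label{lem:bil}
Let $\A'\subseteq\A$ and $\B'\subseteq\B$. For every axis-parallel square $Q$,
$$\frac1{|Q|}\int_Q|F_{\A'}F_{\B'}|^2\lesssim\big(\avg{|F_{\A'}|^2}+\beta\big)\big(\avg{|F_{\B'}|^2}+\beta\big).$$
\end{lemma}
\begin{proof}
Put $X:=|F_{\A'}|^2-g_{\A'}$ and $Y:=|F_{\B'}|^2-g_{\B'}$. Then
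$$|F_{\A'}F_{\B'}|^2=XY+g_{\A'}|F_{\B'}|^2+g_{\B'}X\le XY+\beta|F_{\B'}|^2+\beta|F_{\A'}|^2 .$$
We integrate this against $\phi_Q$. The last two terms give acceptable contributions, since $\phi_Q\lesssim w_Q$.

By \eqref{eq:trans}, $\widehat X$ is supported where $|\eta_2|\le\frac34|\eta_1|$, and $\widehat Y$ is supported where $|\eta_1'|\le\frac34|\eta_2'|$. Let $Q$ have side $r^{-1}$. If two such frequencies satisfy $\eta+\eta'\in[-r,r]^2$, then
$$|\eta_1|\le r+\tfrac34|\eta_2'|,\qquad|\eta_2'|\le r+\tfrac34|\eta_1| ,$$
and so $\eta,\eta'\in[-4r,4r]^2$. As $\widehat{\phi_Q}$ is supported in $[-r,r]^2$, it follows that
$$\int XY\phi_Q=\int(X*\psi_r)(Y*\psi_r)\phi_Q .$$
Now $|X|\le|F_{\A'}|^2+\beta$, so \eqref{eq:weights} gives $|X*\psi_r|\lesssim(\avg{|F_{\A'}|^2}+\beta)/w_Q$. The same holds for $Y$, with $\B'$ in place of $\A'$. Since $\int\phi_Qw_Q^{-2}\lesssim|Q|$, the lemma follows.
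\end{proof}

Fix $\alpha>0$ and an integer $K\ge1$, and define
\begin{equation}\label{eq:U}
U:=\{x\in\R^2:|F_\A(x)|>\alpha\ \text{ and }\ |F_\B(x)|>\alpha\}.
\end{equation}
Apply Lemma \ref{lem:blocks} to $\A$ and to $\B$. Let $\I$ be the family of all the blocks obtained, and define $G$ and $H$ by \eqref{eq:highlow}.

\begin{lemma}[High-domination]\label{lem:dom}
There is an absolute constant $C_1$ such that every axis-parallel square $Q$ with $|U\cap Q|\ge K^{-2}|Q|$ satisfies
$$\alpha^2\le C_1K\big(\beta+\avg{|H|}\big).$$
\end{lemma}
\begin{proof}
Let $Q$ have side $r^{-1}$, and put $\sigma:=\avg G+\beta$. By \eqref{eq:highlow}, $\sigma\lesssim\beta+\avg{|H|}$. So it is enough to show that $\alpha^2\lesssim K\sigma$.

For a block $I$ of $\A$, let $\pi(I)$ be the smallest interval containing the first coordinates of $\bigcup_{j\in I}\theta_j$. By \eqref{eq:trans}, these intervals are disjoint. Call $I$ \emph{long} if $|\pi(I)|\ge r$, and \emph{short} otherwise. Let $\A'$ be the union of the long blocks of $\A$. Define $\B'\subseteq\B$ in the same way, using second coordinates.

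\medskip\noindent\underline{Short blocks.}
Let $I$ be a short block of $\A$. By \eqref{eq:trans}, two points from different sets $\theta_j$, $j\in I$, differ by at most $r$ in each coordinate. Two points from the same set can be compared through a second set, since $\#I\ge2$. Hence $\widehat{F_I}$ is supported in a translate of $[-2r,2r]^2$, and $|F_I|\le|F_I|*|\psi_r|$. Cauchy--Schwarz and \eqref{eq:weights} now give $|F_I|^2\lesssim\avg{|F_I|^2}$ on $Q$.

There are at most $K$ short blocks in $\A$. We sum over them by Cauchy--Schwarz, and add the exceptional set from Lemma \ref{lem:blocks}. Arguing in the same way for $\B$, we obtain
\begin{equation}\label{eq:short}
|F_\A-F_{\A'}|+|F_\B-F_{\B'}|\le C(K\sigma)^{1/2}\qquad\text{on }Q.
\end{equation}

\medskip\noindent\underline{Long blocks.}
For blocks $I,I'$ of $\A$, the integral $\int F_I\overline{F_{I'}}w_Q$ vanishes unless $\dist(\pi(I),\pi(I'))\le r$. For a given long block $I$, this leaves $O(1)$ long blocks $I'$. By Cauchy--Schwarz, $\avg{|F_{\A'}|^2}\lesssim\avg G$. Likewise $\avg{|F_{\B'}|^2}\lesssim\avg G$. Lemma \ref{lem:bil} then gives
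\begin{equation}\label{eq:long}
\int_Q|F_{\A'}F_{\B'}|^2\lesssim\sigma^2|Q| .
\end{equation}

If the right-hand side of \eqref{eq:short} exceeds $\alpha/2$, we are done. If not, then $|F_{\A'}|$ and $|F_{\B'}|$ both exceed $\alpha/2$ on $U\cap Q$. In that case \eqref{eq:long} gives $\alpha^4K^{-2}\lesssim\sigma^2$, as required.
\end{proof}

\section{Main estimates}
\subsection{Proof of Theorem \ref{thm:weak}}
We shall use twice that Chebyshev's inequality settles small levels: for any set of indices $I$ and any $C_0\ge 1$,
\begin{equation}\label{eq:cheb}
\alpha^6|\{|F_I|>\alpha\}|\le\alpha^4M\le C_0^2\beta^2M\qquad\text{if }\alpha^2\le C_0\beta .
\end{equation}

\subsubsection{The broad estimate}
\begin{prop}\label{prop:broad}
If $\A$ and $\B$ are transverse, then the set $U$ in \eqref{eq:U} satisfies $\alpha^6|U|\lesssim\beta^2M$.
\end{prop}
\begin{proof}
We may assume that \eqref{eq:trans} holds. Let $C_1$ be the constant in Lemma \ref{lem:dom}, and choose
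$$K:=\Big\lfloor\frac{\alpha^2}{2C_1\beta}\Big\rfloor .$$
By \eqref{eq:cheb} we may assume $K\ge2$, so that $K\approx\alpha^2/\beta$.

Let $\mathcal Q$ be the family of maximal dyadic squares $Q$ with $|U\cap Q|>K^{-2}|Q|$. The set $U$ is open and has finite measure, so these squares are disjoint and cover $U$. By maximality, $|U\cap Q|\le4K^{-2}|Q|$ for each of them.

For $Q\in\mathcal Q$, Lemma \ref{lem:dom} gives $\beta+\avg{|H|}\ge\alpha^2/(C_1K)\ge2\beta$. By \eqref{eq:weights}, $\mathcal MH\gtrsim\beta$ on $Q$. The maximal theorem and Lemma \ref{lem:high} now give
$$|U|\le\frac4{K^2}\sum_{Q\in\mathcal Q}|Q|\lesssim\frac{\|\mathcal MH\|_2^2}{K^2\beta^2}\lesssim\frac{\|H\|_2^2}{K^2\beta^2}\lesssim\frac{M}{K^3\beta}\approx\frac{\beta^2M}{\alpha^6}.\qedhere$$
\end{proof}

\subsubsection{Removing the broad hypothesis}
Let $W_N$ be the best constant in \eqref{eq:weak} over all convex chains of at most $N$ sets. Since $|F|^2\le N\beta$, Chebyshev's inequality shows that $W_N\le N^2<\infty$.

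Apply Lemma \ref{lem:blocks} to $\{1,\dots,N\}$ with $K=K_0:=2\cdot12^3$. By \eqref{eq:cheb} we may assume that $(2K_0\beta)^{1/2}\le\alpha/2$. Then every point $x$ with $|F(x)|>\alpha$ satisfies $\sum_I|F_I(x)|>\alpha/2$, where the sum is over the blocks. There are two cases.

\medskip\noindent\underline{Narrow case:} some block has $|F_I(x)|>\alpha/12$. Each block is itself a convex chain, so the set of such $x$ has measure at most
$$\sum_IW_N\Big(\frac{12}\alpha\Big)^6\beta(I)^2M(I)\le\frac{12^6W_N}{K_0^2}\cdot\frac{\beta^2M}{\alpha^6}=\frac{W_N}4\cdot\frac{\beta^2M}{\alpha^6}.$$

\medskip\noindent\underline{Broad case:} every block has $|F_I(x)|\le\alpha/12$. The three largest terms then add up to at most $\alpha/4$, so the others add up to more than $\alpha/4$. Hence four blocks satisfy $|F_I(x)|>\alpha/(4K_0)$. By Lemma \ref{lem:four}, two of them are transverse. We apply Proposition \ref{prop:broad} at level $\alpha/(4K_0)$ to each of the at most $K_0^2$ transverse pairs. The set of such $x$ therefore has measure $O(\alpha^{-6}\beta^2M)$.

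\medskip
It follows that $W_N\le W_N/4+C$ with $C$ absolute. As $W_N$ is finite, $W_N\lesssim1$. This proves Theorem \ref{thm:weak}.\qed

\subsection{Proof of Proposition \ref{prop:tri}}\label{sec:triangles}
We need the following lemma, which is proved in the appendix.

\begin{lemma}[Truncation]\label{lem:trunc}
Let $\theta$ be a non-degenerate closed triangle, let $f$ be a Schwartz function with Fourier support in $\theta$, and let $t>0$. Then $f=a+b$, where $a,b\in L^2$ have Fourier support in $\theta$ and
$$\|a\|_\infty\lesssim t,\qquad\|b\|_2^2\lesssim\int_{\{|f|>t\}}|f|^2 .$$
\end{lemma}

The case $p=2$ of the proposition is Plancherel's theorem, so let $p>2$. Schwartz functions with Fourier support in $\theta_j$ approximate $f_j$ in $L^2$, and hence in $L^p$. We may therefore assume that each $f_j$ is Schwartz and non-zero. Put $m_j:=\|f_j\|_p^2$, and normalise so that $\sum_jm_j=1$.

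\subsubsection{Splitting by amplitude}
For $k\in\Z$, let $f_j=a_{j,k}+b_{j,k}$ be the decomposition of Lemma \ref{lem:trunc} with $t=2^km_j^{1/2}$. Define
$$f_{j,k}:=a_{j,k+1}-a_{j,k}=b_{j,k}-b_{j,k+1},\qquad F_k:=\sum_jf_{j,k},\qquad M_k:=\sum_j\|f_{j,k}\|_2^2 .$$
We have $b_{j,k}=0$ for large $k$, and $a_{j,k}\to0$ uniformly as $k\to-\infty$. Hence $F:=\sum_jf_j=\sum_kF_k$, and $F_k=0$ for large $k$. The first expression for $f_{j,k}$ gives
\begin{equation}\label{eq:betak}
\sum_j\|f_{j,k}\|_\infty^2\lesssim2^{2k}.
\end{equation}
The second gives
\begin{equation}\label{eq:Mk}
\sum_k2^{k(p-2)}M_k\lesssim\sum_j\int|f_j|^2\sum_{k:\,2^km_j^{1/2}<|f_j|}2^{k(p-2)}\lesssim_p\sum_jm_j^{1-p/2}\|f_j\|_p^p=1 .
\end{equation}

\subsubsection{Summing the level sets}
For $n\in\Z$, let $E_{k,n}:=\{2^{k+n}<|F_k|\le2^{k+n+1}\}$. By \eqref{eq:betak} and Cauchy--Schwarz, this set is empty unless $2^n\le CN^{1/2}$. Chebyshev's inequality and Theorem \ref{thm:weak} give
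$$|E_{k,n}|\lesssim2^{-2k}\min\{2^{-2n},2^{-6n}\}\,M_k .$$
Set $\Phi_n:=\sum_k2^{k+n+1}\chi_{E_{k,n}}$, so that $|F|\le\sum_n\Phi_n$. At each point, $\Phi_n$ is at most twice its largest term. Using \eqref{eq:Mk}, we obtain
$$\|\Phi_n\|_p^p\lesssim_p\sum_k2^{(k+n)p}|E_{k,n}|\lesssim_p2^{np}\min\{2^{-2n},2^{-6n}\}.$$
Therefore
\begin{equation}\label{eq:last}
\|F\|_p\le\sum_n\|\Phi_n\|_p\lesssim_p\sum_{n<0}2^{n(1-2/p)}+\sum_{1\le2^n\le CN^{1/2}}2^{n(1-6/p)}\lesssim_pD_p(N).
\end{equation}
This proves Proposition \ref{prop:tri}, and with it Theorem \ref{thm:main} and Corollary \ref{cor:ideal}.\qed

\begin{remark}
The gap in Remark \ref{rem:gap} comes from the triangle inequality in \eqref{eq:last}. If only one $F_k$ is present, the $\Phi_n$ have disjoint supports, and we get $(\log 2N)^{1/6}$ at $p=6$. In general, many of the $F_k$ might have comparable size on the same set, and our argument does not exclude this.
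\end{remark}

\section{Special examples}\label{sec:examples}
\subsection{Exponential sums}
\begin{proof}[Proof of Corollary \ref{cor:sums}]
After a rotation, the points of $\Lambda$ have distinct first coordinates. Split $\Lambda$ into the vertices on the lower boundary of its convex hull and the remaining ones. The first part is a convex chain of singletons, and so is the image of the second part under $\xi\mapsto-\xi$. We may thus assume that $\Lambda$ is a convex chain.

Let $P$ be the exponential sum, and put $f_\xi(x):=a_\xi e^{2\pi i\xi\cdot x}\phi(\varepsilon x)$. For small $\varepsilon>0$, the squares $\xi+[-\varepsilon,\varepsilon]^2$ form a convex chain. Here $\beta\approx\|a\|_{\ell^2}^2$ and $M\approx\varepsilon^{-2}\|a\|_{\ell^2}^2$. By \eqref{eq:strong},
$$\varepsilon^2\int|P(x)|^p\phi(\varepsilon x)^p\,dx\lesssim_pB_p(N)^p\|a\|_{\ell^2}^p .$$
The function $|P|^p$ is almost periodic, so the left-hand side tends to $\|\phi\|_p^p\|P\|_{\mathbb B^p}^p$ as $\varepsilon\to0$. When $p=6$ and $a_\xi=1$, the quantity $\|P\|_{\mathbb B^6}^6$ is the number of solutions in the statement.
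\end{proof}

For example, the frequencies of a Laplace eigenfunction $u$ on a flat two-dimensional torus lie on a circle. With normalised measure we get $\|u\|_{L^p}\lesssim_p\|u\|_{L^2}$ for all $p<6$, uniformly in the torus and the eigenvalue. Special sets can do better at $p=6$: Xie and Zhang \cite{XZ} showed that the energy bound holds without the logarithm for $\{z\in\Z^2:|z|^2=n\}$.

\subsection{Sharpness}
Let $P_N(x):=\sum_{n=1}^Ne^{2\pi i(nx_1+n^2x_2)}$. Near the origin $|P_N|\gtrsim N$ on a set of measure $\gtrsim N^{-3}$, so $\|P_N\|_{L^p(\T^2)}\gtrsim N^{1-3/p}$. Bourgain \cite[p.~118]{Bou} showed that $\|P_N\|_{L^6(\T^2)}\gtrsim N^{1/2}(\log N)^{1/6}$. Hence $B_p(N)$ cannot be lowered in Corollary \ref{cor:sums}, or in \eqref{eq:strong}.

An affine map sends the frequencies of $P_N$ to the points of the parabola above the midpoints of $N$ equal subintervals of $[0,1]$. Take this partition with $R=N^2$, and test \eqref{eq:dec} on the functions from the preceding proof. This gives $\Dec_p\gtrsim_p B_p(N)$, which is the lower bound claimed in Remark \ref{rem:gap}.

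\appendix
\section{Truncation inside a triangle}
We use the $K$-closedness of the couple of Hardy spaces $(H^2(\T^2),H^\infty(\T^2))$, in the following form.

\begin{ltheorem}[{\cite[Theorem 3]{KX}}]\label{thm:kx}
Let $f\in L^2(\T^2)$ have Fourier coefficients supported in $\Z_{\ge0}^2$, and suppose that $f=u+v$ with $u\in L^\infty(\T^2)$ and $v\in L^2(\T^2)$. Then $f=a+b$, where $a$ and $b$ have Fourier coefficients supported in $\Z_{\ge0}^2$ and
$$\|a\|_{L^\infty(\T^2)}\lesssim\|u\|_{L^\infty(\T^2)},\qquad\|b\|_{L^2(\T^2)}\lesssim\|v\|_{L^2(\T^2)} .$$
\end{ltheorem}

\begin{proof}[Proof of Lemma \ref{lem:trunc}]
\underline{Step 1: a quadrant.}
Let $h$ be a Schwartz function with Fourier support in $[0,\infty)^2$, and let $h=u+v$ with $u\in L^\infty$ and $v\in L^2$. We claim that $h=a+b$, where $a$ and $b$ have distributional Fourier support in $[0,\infty)^2$, and $\|a\|_\infty\lesssim\|u\|_\infty$, $\|b\|_2\lesssim\|v\|_2$.

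By Poisson summation, the periodisation $h_L:=\sum_{n\in\Z^2}h(\cdot+Ln)$ has its frequencies in the quadrant. On $Q_L:=[-L/2,L/2]^2$ we write $h_L=u+(v+h_L-h)$. Here $\|h_L-h\|_{L^2(Q_L)}\to0$ as $L\to\infty$. After rescaling, Theorem \ref{thm:kx} gives $h_L=a_L+b_L$, where $a_L$ and $b_L$ are periodic with frequencies in the quadrant, and
$$\|a_L\|_\infty\lesssim\|u\|_\infty,\qquad\|b_L\|_{L^2(Q_L)}\lesssim\|v\|_2+o(1).$$
Along some sequence $L\to\infty$, the functions $a_L$ converge weak-$*$ in $L^\infty(\R^2)$ to a function $a$. Its Fourier support lies in the closed quadrant. On every ball, $b_L$ converges weakly in $L^2$ to $b:=h-a$. The claim follows from the weak lower semicontinuity of the norms. It is invariant under affine changes of the frequency variable, so it holds for every closed sector of opening less than $\pi$.

\medskip\noindent\underline{Step 2: a triangle.}
The lemma is also affine invariant, so we may take $\theta$ to be a fixed triangle. Let $\lambda_1,\lambda_2,\lambda_3$ be its barycentric coordinates, so that $\theta=\{\lambda_1,\lambda_2,\lambda_3\ge0\}$. Choose $\rho_\nu,\widetilde\rho_\nu\in C_c^\infty(\{\lambda_\nu>0\})$ such that $\sum_\nu\rho_\nu=1$ on $\theta$ and $\widetilde\rho_\nu=1$ on the support of $\rho_\nu$. The corresponding Fourier multipliers $\rho_\nu(D)$ and $\widetilde\rho_\nu(D)$ are bounded on $L^2$ and on $L^\infty$.

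Put $u:=f\chi_{\{|f|\le t\}}$ and $v:=f-u$. The Schwartz function $\rho_\nu(D)f=\rho_\nu(D)u+\rho_\nu(D)v$ has Fourier support in the sector $\Sigma_\nu:=\{\lambda_\mu\ge0\text{ for }\mu\ne\nu\}$. Step 1 writes it as $a_\nu+b_\nu$, with Fourier supports in $\Sigma_\nu$ and with $\|a_\nu\|_\infty\lesssim t$, $\|b_\nu\|_2\lesssim\|v\|_2$. Define
$$a:=\sum_\nu\widetilde\rho_\nu(D)a_\nu,\qquad b:=\sum_\nu\widetilde\rho_\nu(D)b_\nu .$$
Then $a+b=f$, and the required bounds hold. In particular $a=f-b\in L^2$. Each summand has Fourier support in $\Sigma_\nu\cap\{\lambda_\nu>0\}\subseteq\theta$.
\end{proof}

\end{document}
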